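\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jj}{\mathsf{j}}

\begin{document}

\title{Shrinking breathers and solitons of the generalized Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Perelman's no-breather theorem fails for the generalized Ricci flow. In every sufficiently large dimension there is a closed simply connected manifold with a shrinking solution that is periodic modulo scaling and diffeomorphisms but is not self-similar. Hence the flow has no strictly monotone scale-invariant entropy. The same construction produces compact shrinking solitons that are not gradient. We also give explicit gradient shrinking solitons with non-zero torsion on $S^4$, which contradict a rigidity statement in the literature. The construction balances the torsion against a term quadratic in the curvature of a connection, as in the Heterotic-Ricci flow, and reduces the problem to a Hopf bifurcation in a predator-prey system.
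\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

This article settles the question of whether the generalized Ricci flow on a closed manifold can have periodic orbits modulo scaling and diffeomorphisms. For the Ricci flow, Perelman \cite{Perelman} showed that every such orbit, or \emph{breather}, is a gradient soliton. In the shrinking case this was the first application of his entropy. Non-trivial Ricci breathers do occur on non-compact manifolds \cite{Chen,Topping}.

The generalized Ricci flow couples the metric to a closed three-form $H$. It is the one-loop renormalization group flow of the bosonic string, and it contains the pluriclosed and generalized K\"ahler-Ricci flows \cite{GFS}. Extending Perelman's shrinking entropy and its consequences to this flow is a basic problem of the theory, on which the following was known:
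\begin{itemize}
\item The steady and expanding functionals have monotone extensions \cite{OSW,Streets08}.
\item The derivative of the natural shrinking entropy contains a negative multiple of $\vert H\vert^2$ \cite[Proposition 6.26]{GFS}. Monotonicity can be restored by adding an auxiliary function that depends on the whole solution \cite[Chapter 6]{GFS}, \cite{Streets22}, but the resulting formulas do not exclude breathers.
\item Perelman's entropy extends to the generalized K\"ahler-Ricci flow of symplectic type on toric Fano manifolds \cite{ASU}.
\item Li and Ye \cite{LiYe} found a shrinking soliton with $H\neq 0$ on $S^2\times\mathbb{R}$. They state that compact gradient shrinking solitons have $H=0$, and they leave the non-gradient case undecided.
\end{itemize}

\noindent
We show that neither the entropy nor the no-breather theorem extends. One ingredient of the construction has an analogue in the Heterotic-Ricci flow of Moroianu, Murcia and Shahbazi \cite{MMS}. In that flow the torsion term competes with a term of the opposite sign, quadratic in the curvature of a connection and weighted by a parameter $\kappa$. Following \cite{BH}, they observe that the quadratic term disappears when their strong solitons are lifted to the total space of a bundle \cite[Section 3.2]{MMS}. Conversely, on a suitable $S^4$-bundle, the uncorrected flow induces on the fibre a flow with such a quadratic term, with $\kappa$ as small as we wish. This term damps a torsion mode of $S^4$ that would otherwise be neutral. Two metric modes feed the torsion and are in turn suppressed by it, and the three oscillate.

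\subsection{Main results and overview}

\begin{itemize}
\item In Section \ref{sec:flow} we study solutions that evolve by homotheties. Theorem \ref{thm:gradient} gives a one-parameter family of gradient shrinking solitons with $H\neq0$ on $S^4$, and Remark \ref{rem:LiYe} locates the error in the argument of \cite{LiYe}.
\item In Section \ref{sec:reduction} we reduce the flow on a family of manifolds of dimension $2n+18$ to a parabolic system on $S^4$ that depends smoothly on $n^{-1/2}$.
\item In Section \ref{sec:dynamics} we compute this system on its centre manifold to third order, and we find a hyperbolic periodic orbit of the truncated equation.
\item In Section \ref{sec:main} we prove the main results. In every sufficiently large dimension, Theorem \ref{thm:breather} gives a non-trivial compact shrinking breather, Corollary \ref{cor:entropy} excludes a shrinking entropy, and Theorem \ref{thm:nongradient} gives a compact shrinking soliton that is not gradient.
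\end{itemize}

\noindent
Our bound on the dimension is not effective, and the lowest dimension of a breather remains to be determined. We make no claim about the pluriclosed flow, for which an entropy may still exist.

\section{The generalized Ricci flow}
\label{sec:flow}

\subsection{Preliminaries}

Manifolds are closed and connected. Forms carry the determinant inner product, $\delta^g$ is the adjoint of $\dd$, and $\Delta_g=\dd\delta^g+\delta^g\dd$ is non-negative. For a form $H$ we set $(H\circ_g H)(v_1,v_2)=\langle v_1\lrcorner H,v_2\lrcorner H\rangle_g$. The \emph{generalized Ricci flow} for a metric $g$ and a closed three-form $H$ is:
\begin{equation}
\label{eq:GRF}
\partial_t g=-2\Ric^g+H\circ_g H\,,\qquad \partial_t H=-\dd\delta^g H\,.
\end{equation}
It is invariant under the scaling $(g,H,t)\mapsto(cg,cH,ct)$.

\begin{definition}
A solution of \eqref{eq:GRF} on $[t_1,t_2]$ is a \emph{shrinking breather} if $(g_{t_2},H_{t_2})=c\,\chi^*(g_{t_1},H_{t_1})$ for a diffeomorphism $\chi$ and a constant $c\in(0,1)$. It is \emph{self-similar} if every $(g_t,H_t)$ is a positive multiple of a pull-back of $(g_{t_1},H_{t_1})$. A breather that is not self-similar is \emph{non-trivial}.
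\end{definition}

\noindent
We will work with the normalized flow, modified by a family of vector fields $X=X_s$:
\begin{equation}
\label{eq:normalized}
\partial_s g=-2\Ric^g+H\circ_g H+6g-\cL_Xg\,,\qquad \partial_s H=-\dd\delta^gH+6H-\cL_XH\,.
\end{equation}
If $\chi_s$ is the flow of $X_s$ and $e^{-6s}=1-6t$, then $e^{-6s}\chi_s^*(g_s,H_s)$ solves \eqref{eq:GRF}. Periodic solutions of \eqref{eq:normalized} therefore give shrinking breathers.

\begin{definition}
A \emph{shrinking soliton} is a pair $(g,H)$ that is a stationary solution of \eqref{eq:normalized} for some vector field $X$. It is \emph{gradient} if $X$ can be chosen to be a gradient.
\end{definition}

\subsection{Homothety flows in four dimensions}

In \cite{MMS}, three-dimensional homothety flows are studied by replacing $H$ with its Hodge dual. In dimension four the dual is a one-form, and the same step gives the following.

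\begin{lemma}
\label{lemma:EW}
Let $K$ be a Killing field on an oriented Riemannian four-manifold such that:
\begin{equation}
\label{eq:EW}
\Ric^g=3g+\tfrac12\big(\vert K\vert^2g-K^\flat\otimes K^\flat\big)\,.
\end{equation}
Then $(g,H=\ast_gK^\flat)$ is a shrinking soliton with $X=0$.
\end{lemma}

\begin{proof}
The form $H$ is closed because $\delta^gK^\flat=0$. The identity $H\circ_gH=\vert K\vert^2g-K^\flat\otimes K^\flat$ gives the first equation. Since $K$ is Killing, $\Delta_gK^\flat=2\Ric^g(K)=6K^\flat$. Hence $\dd\delta^gH=\Delta_gH=6H$.
\end{proof}

\begin{theorem}
\label{thm:gradient}
The sphere $S^4$ carries a one-parameter family of pairwise non-isomorphic gradient shrinking solitons with $H\neq0$.
\end{theorem}

\begin{proof}
Fix $r_0\in(0,\pi)$. On $[0,r_0]$ set $V=3(r\cot r-r_0\cot r_0)$ and $a=V(0)^{-1/2}\sin r$. The function $V$ is positive on $[0,r_0)$ and has a simple zero at $r_0$. Let $\varphi$ be an angle of period $4\pi/\vert V'(r_0)\vert$ and define:
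\begin{equation*}
g=V^{-1}\dd r^2+V\dd\varphi^2+a^2g_{S^2}\,,\qquad K=2\partial_\varphi\,.
\end{equation*}
The two-sphere closes smoothly at $r=0$, since $V$ is even, $a$ is odd and $V(0)a'(0)^2=1$. The circle closes smoothly at $r_0$ by the choice of period. Thus $g$ is a metric on $S^4$. Its Ricci eigenvalues along $\partial_\varphi$, $\partial_r$ and $S^2$ are, respectively:
\begin{equation*}
-\frac{(a^2V')'}{2a^2}=3\,,\qquad -\frac{(a^2V')'}{2a^2}-\frac{2Va''}{a}=3+2V\,,\qquad \frac{1-(Vaa')'}{a^2}=3+2V\,,
\end{equation*}
where we used $V'\sin^2r=3(\sin r\cos r-r)$. As $\vert K\vert^2=4V$, Equation \eqref{eq:EW} holds. Finally, $\max\vert H\vert^2=4V(0)$ is strictly increasing in $r_0$.
\end{proof}

\begin{remark}
These metrics are not new. Equation \eqref{eq:EW} is an Einstein-Weyl equation in the Gauduchon gauge \cite{Tod}, and its compact solutions of cohomogeneity one are described in \cite{MPPS}. Its relation to connections with torsion $\ast_gK^\flat$ is due to Ferreira \cite{Ferreira}. The point of Lemma \ref{lemma:EW} is that $H$ shrinks at exactly the same rate as $g$.
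\end{remark}

\begin{remark}
\label{rem:LiYe}
Theorem \ref{thm:gradient} contradicts Theorem 1.1 of the arXiv version of \cite{LiYe}. Put $\beta=\delta^gH+\nabla f\lrcorner H$. In the normalization of that paper, the proof combines the two identities:
\begin{equation*}
\int\big(\tfrac12\vert\beta\vert^2-\tfrac16\vert H\vert^2\big)e^{-f}=0\,,\qquad \int\big(\vert\beta\vert^2-\vert H\vert^2\big)e^{-f}=0\,.
\end{equation*}
The first holds for the full tensor norms and the second for the determinant norms. On $k$-forms the squares of these norms differ by the factor $k!$, so the two identities coincide.
\end{remark}

\section{Reduction to the four-sphere}
\label{sec:reduction}

This section describes the manifolds that carry our examples and writes the flow on them as a system on $S^4$. From now on $g_0$ is the round metric of the unit sphere $S^4\subset\mathbb{R}^5$, and:
\begin{gather*}
K=x_1\partial_2-x_2\partial_1\,,\qquad \xi=x_4\partial_5-x_5\partial_4\,,\\
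B_0=x_3\,\dd x_4\wedge\dd x_5+x_4\,\dd x_5\wedge\dd x_3+x_5\,\dd x_3\wedge\dd x_4\,.
\end{gather*}
We have $\dd B_0=\pm3\ast K^\flat$, $\delta B_0=0$ and $\delta\dd B_0=6B_0$. Operators without a label refer to $g_0$, and $\int$ denotes the average over $(S^4,g_0)$.

\subsection{The manifolds}

For $\vert\theta\vert<1/6$ put $m_1=\frac13+\theta$ and $m_2=\frac13-2\theta$. Let $g_1$ and $g_2$ be the Fubini-Study metrics on $\CP^2$ and $\CP^1$ with $\Ric^{g_j}=3(1+m_j)g_j$, and let $\omega_j$ be their K\"ahler forms. In terms of the integral generators, the class of $\sqrt{6m_1}\,\omega_1+\sqrt{6m_2}\,\omega_2$ is proportional to:
\begin{equation*}
\Big(\frac{3\sqrt{m_1}}{1+m_1}\,,\ \frac{2\sqrt{m_2}}{1+m_2}\Big)\,.
\end{equation*}
We call $\theta$ \emph{admissible} if the ratio of these numbers is rational. The ratio is strictly monotone in $\theta$, so admissible values are dense. For admissible $\theta$ there is a simply connected circle bundle $N_\theta\to\CP^2\times\CP^1$ with a multiple $\eta$ of a connection form such that $\dd\eta=\sum_j\sqrt{6m_j}\,\omega_j$. For constants $\ell,p_1,p_2$, consider the homogeneous metric:
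\begin{equation*}
g_\theta(\ell,p_1,p_2)=e^{\ell}\eta^2+e^{-p_1}g_1+e^{-p_2}g_2\,.
\end{equation*}
Its Ricci eigenvalues along the circle and along the $j$-th factor are:
\begin{equation}
\label{eq:RicN}
6m_1e^{\ell+2p_1}+3m_2e^{\ell+2p_2}\,,\qquad 3(1+m_j)e^{p_j}-3m_je^{\ell+2p_j}\,.
\end{equation}
In particular, $g_\theta(0,0,0)$ is one of the Einstein metrics of \cite{WangZiller}, with Einstein constant $3$.

Next, let $E_n=S^{2n+1}\times_{S^1}S^4\to\CP^n$ be the bundle associated with the Hopf fibration through the circle action generated by $\xi$. Let $g_{\mathrm{FS}}$ be the Fubini-Study metric with Einstein constant $3$. The curvature $\Omega$ of the Hopf connection is $\pm\frac{3}{n+1}$ times the K\"ahler form. With $\eps=n^{-1/2}$ we obtain:
\begin{equation*}
\kappa:=\vert\Omega\vert^2_{g_{\mathrm{FS}}}=\frac{9\eps^2}{(1+\eps^2)^2}\,.
\end{equation*}
We extend circle-invariant tensors from $S^4$ to $E_n$ by zero on the horizontal distribution. The sign of $\Omega$ is fixed so that the extension of a form $\beta$ has exterior derivative $\dd\beta+\Omega\wedge(\xi\lrcorner\beta)$.

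For admissible $\theta_1,\theta_2$ we set:
\begin{equation*}
M=E_n\times N_{\theta_1}\times N_{\theta_2}\,.
\end{equation*}
This manifold is simply connected and has dimension $2n+18$.

\subsection{The reduced system}

Consider a metric $g$, a two-form $B$ and functions $\psi,\rho,\ell^i,p^i_1,p^i_2$ $(i=1,2)$ on $S^4$, all invariant under $\xi$. They define on $M$:
\begin{equation*}
\bar g=g+e^{2\eps\rho}g_{\mathrm{FS}}+\sum_{i=1}^2g_{\theta_i}(\ell^i,p^i_1,p^i_2)\,,\qquad \bar B=B+\psi\,\Omega\,,\qquad \bar H=\dd\bar B=H+\Omega\wedge\alpha\,,
\end{equation*}
where $H=\dd B$ and $\alpha=\dd\psi+\xi\lrcorner B$ are computed on $S^4$. We put $k=\vert\Omega\vert^2_{\bar g}=\kappa e^{-4\eps\rho}$. We denote by $D=\mathrm{Tr}_g(\nabla^g-\nabla^{g_0})$ the DeTurck vector field \cite{DeTurck}, and we set:
\begin{equation*}
\Phi=2n\eps\rho+\sum_i\big(\tfrac12\ell^i-2p^i_1-p^i_2\big)\,.
\end{equation*}

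\begin{definition}
The \emph{reduced system} is the following system on $S^4$. The last two equations are imposed for $i=1,2$, with the index $i$ omitted and $m_j=m_j(\theta_i)$.
\begin{align}
(\partial_s-\cL_D)g&=-2\Ric^g+6g+H\circ_gH-k\,\xi^\flat\otimes\xi^\flat+k\,\alpha\otimes\alpha\nonumber\\
&\qquad+4\,\dd\rho^2+\sum_i\big(2(\dd p^i_1)^2+(\dd p^i_2)^2+\tfrac12(\dd\ell^i)^2\big)\,,\label{eq:g}\\
(\partial_s-\cL_D)B&=-\Delta_gB+6B-k\,\xi^\flat\wedge\alpha\,,\label{eq:B}\\
(\partial_s-\cL_D)\psi&=-\delta^g\alpha-4\eps\langle\dd\rho,\alpha\rangle_g+6\psi-(\delta^gB)(\xi)\,,\label{eq:psi}\\
(\partial_s-\cL_D)\rho&=-\Delta_g\rho+\tfrac{3}{\eps}(1-e^{-2\eps\rho})+\tfrac{\eps k}{2}(\vert\xi\vert_g^2+\vert\alpha\vert_g^2)\,,\label{eq:rho}\\
(\partial_s-\cL_D)p_j&=-\Delta_gp_j+6\big((1+m_j)e^{p_j}-m_je^{\ell+2p_j}-1\big)\,,\label{eq:p}\\
(\partial_s-\cL_D)\ell&=-\Delta_g\ell+6\big(1-2m_1e^{\ell+2p_1}-m_2e^{\ell+2p_2}\big)\,.\label{eq:l}
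\end{align}
\end{definition}

\begin{proposition}
\label{prop:reduction}
For every solution of the reduced system, $(\bar g,\bar H)$ solves \eqref{eq:normalized} on $M$ with $X=\nabla^{\bar g}\Phi-D$.
\end{proposition}

\begin{proof}
Besides $g$, the metric $\bar g$ has seven blocks. Each is a fixed metric of rank $d_a$ multiplied by a function $e^{2\phi_a}$ on $S^4$, and $\Phi=\sum d_a\phi_a$. On the dense set where $\xi\neq0$, $\bar g$ is a metric on a torus bundle over a multiply warped product. The submersion formulas \cite[Chapter 9]{Besse} show that $\Ric^{\bar g}+\nabla^{\bar g}\dd\Phi$ is block diagonal. As in \cite{Lott}, the Hessian of $\Phi$ cancels the terms produced by the volume of the seven blocks. The block along $S^4$ is:
\begin{equation*}
\Ric^g+\tfrac k2\,\xi^\flat\otimes\xi^\flat-\sum_ad_a\,\dd\phi_a^2\,.
\end{equation*}
The eigenvalue along $\CP^n$ is $3e^{-2\eps\rho}-\frac{k}{2n}\vert\xi\vert_g^2+\eps\Delta_g\rho$. The eigenvalues along $N_{\theta_i}$ are those in \eqref{eq:RicN} plus $\Delta_g\phi_a$. The tensor $\bar H\circ_{\bar g}\bar H$ is also block diagonal. It equals $H\circ_gH+k\,\alpha\otimes\alpha$ along $S^4$, has eigenvalue $\frac kn\vert\alpha\vert_g^2$ along $\CP^n$, and vanishes along $N_{\theta_i}$. The invariant vertical field $D$ preserves the horizontal distribution. Hence the first equation in \eqref{eq:normalized} is equivalent to \eqref{eq:g} and \eqref{eq:rho}--\eqref{eq:l}.

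The operator $\delta_\Phi=\delta^{\bar g}+\nabla^{\bar g}\Phi\lrcorner$ is the adjoint of $\dd$ for the measure $e^{-\Phi}\nu_{\bar g}$, which is locally the product of the volume $\nu_g$ with a fixed measure. It follows that $\delta_\Phi\bar H$ is the pull-back of a $\mathrm{U}(n+1)$-invariant two-form on $E_n$. Every such form can be written $B'+\psi'\Omega$, and it satisfies:
\begin{equation*}
\vert B'+\psi'\Omega\vert_{\bar g}^2=\vert B'\vert_g^2+k\psi'^2\,,\qquad
\langle\bar H,\dd(B'+\psi'\Omega)\rangle_{\bar g}=\langle H,\dd B'\rangle_g+k\langle\alpha,\dd\psi'+\xi\lrcorner B'\rangle_g\,.
\end{equation*}
Integration by parts gives:
\begin{equation}
\label{eq:codiff}
\delta_\Phi\bar H=\delta^gH+k\,\xi^\flat\wedge\alpha+k^{-1}\delta^g(k\alpha)\,\Omega\,.
\end{equation}
Equations \eqref{eq:B} and \eqref{eq:psi} therefore say that $(\partial_s-\cL_D)\bar B+\delta_\Phi\bar H-6\bar B$ is the exterior derivative of the extension of $-\delta^gB$. Applying $\dd$ yields the second equation in \eqref{eq:normalized}.
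\end{proof}

\begin{remark}
The term $-k\,\xi^\flat\otimes\xi^\flat$ in \eqref{eq:g} is quadratic in the curvature $\Omega\otimes\xi$ of $E_n$. It opposes $H\circ_gH$, just as the quadratic curvature term of the Heterotic-Ricci flow does. In \cite[Section 3.2]{MMS} the lifted metric is indefinite. Here the term acts on the fibre instead of the base, and $\bar g$ is Riemannian.
\end{remark}

\section{Dynamics near the round sphere}
\label{sec:dynamics}

The reduced system makes sense for all real $(\eps,\theta_1,\theta_2)$ near zero and depends smoothly on them. At $\eps=0$ it has the stationary solution given by $g=g_0$ with all other unknowns zero. In this section we study the nearby solutions by means of a centre manifold, a method used for the Ricci flow in \cite{GIK}.

\subsection{Neutral deformations}

Let $\Gamma=\mathbb{Z}_2\times\mathbb{Z}_2\times\mathrm{O}(2)$ act on $x_2$, $x_3$ and $(x_4,x_5)$. We require $B$ to transform under $\Gamma$ like $B_0$, $\psi$ to transform like $x_3$, and the other unknowns to be invariant. The reduced system respects these conditions. Let $\mathcal{Z}\subset\mathcal{X}$ be the Sobolev spaces of class $H^6$ and $H^4$ of such tuples $\mathsf{u}=(g-g_0,B,\psi,\rho,\ell^i,p^i_j)$. Since $H^4(S^4)$ is an algebra, the system takes the form:
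\begin{equation}
\label{eq:abstract}
\partial_s\mathsf{u}=L\mathsf{u}+R(\mathsf{u},\eps,\theta_1,\theta_2)\,,
\end{equation}
where $L\colon\mathcal{Z}\to\mathcal{X}$ is linear, $R$ is smooth near the origin with values in $\mathcal{X}$, and both $R$ and $\partial_{\mathsf{u}}R$ vanish at the origin. We write $p^i_1=p^i+w^i$ and $p^i_2=p^i-2w^i$.

\begin{lemma}
\label{lemma:spectrum}
The spectrum of $L$ is real and discrete, and $\Vert(\mathrm{i}\omega-L)^{-1}\Vert_{\mathcal{X}\to\mathcal{X}}\leq C/\vert\omega\vert$ for real $\omega$ with $\vert\omega\vert$ large. The eigenvalue $0$ is semisimple. Its eigenspace consists of the tuples $\mathsf{u}_0(y_1,y_2,z)$ whose only non-zero components are:
\begin{equation*}
w^i=y_i\,x_1\,,\qquad B=zB_0\,,\qquad\psi=z\,x_3\,.
\end{equation*}
The spectral projection $P$ onto this space is given by $y_i=5\int w^ix_1$ and $z=\frac53\int\langle B,B_0\rangle$.
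\end{lemma}

\begin{proof}
The operator $L$ is a lower-order perturbation of $-\nabla^*\nabla$. This gives the resolvent estimate and the discreteness of the spectrum. Write $\gamma$ for the variation of $g$ and $\gamma^\circ$ for its trace-free part. The components of $L$ are:
\begin{gather*}
\gamma\mapsto(6-\nabla^*\nabla)\gamma-8\gamma^\circ\,,\qquad \rho\mapsto(6-\Delta)\rho\,,\qquad w\mapsto(4-\Delta)w\,,\\
(p,\ell)\mapsto(-\Delta p+4p-2\ell\,,\ -\Delta\ell-12p-6\ell)\,,\\
(B,\psi)\mapsto\big((6-\Delta)B\,,\ (6-\Delta)\psi-\delta(\xi\lrcorner B)-(\delta B)(\xi)\big)\,.
\end{gather*}
The constant matrix acting on $(p,\ell)$ has eigenvalues $6$ and $-8$, and the last block is triangular. Hence the spectrum is real.

The eigenvalues of $\Delta$ on functions are $0,4,10,18,\dots$. Thus $6-\Delta$ is invertible on functions, and the blocks of $\gamma$, $\rho$ and $(p,\ell)$ are invertible. The only $\Gamma$-invariant linear function is $x_1$, up to scale. On two-forms, the kernel of $6-\Delta$ is spanned by the forms $\dd x_a\wedge\dd x_b$ and the contractions of $\dd x_a\wedge\dd x_b\wedge\dd x_c$ with the position vector \cite{IT}. Among these, only $B_0$ is odd in each of $x_3,x_4,x_5$. Finally:
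\begin{equation}
\label{eq:alpha0}
\alpha_0:=\xi\lrcorner B_0=(x_4^2+x_5^2)\,\dd x_3-x_3(x_4\dd x_4+x_5\dd x_5)\,,\qquad\delta\alpha_0=2x_3\,,
\end{equation}
so $B=B_0$ forces $\psi=x_3$. The three functionals in the statement vanish on the range of $L$ and are dual to this basis of the kernel, which proves the remaining claims.
\end{proof}

\noindent
The modes $y_i$ are products of an eigenfunction on one factor with an unstable tensor on another, a type of deformation familiar for products of Einstein manifolds \cite{Kroencke}. The manifolds $N_\theta$ were chosen to make them neutral at $\theta=0$.

\subsection{The equation on the centre manifold}

Lemma \ref{lemma:spectrum} verifies the hypotheses of the centre manifold theorem with parameters in Hilbert spaces \cite[Chapter 2, Theorems 2.20 and 3.3]{HI}, which allows $R$ to map $\mathcal{Z}$ to $\mathcal{X}$. The theorem provides a map $\Psi(\mathsf{u}_0,\eps,\theta)\in\mathcal{Z}\cap\ker P$ of class $C^5$ near the origin, with $\Psi$ and $\partial_{\mathsf{u}_0}\Psi$ vanishing there, and with the following property. If $\mathsf{u}_0(s)$ is a small solution of:
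\begin{equation}
\label{eq:centre}
\dot{\mathsf{u}}_0=PR(\mathsf{u}_0+\Psi,\eps,\theta)\,,
\end{equation}
then $\mathsf{u}_0+\Psi$ solves \eqref{eq:abstract}.

These solutions are smooth. Indeed, $H^6\subset C^3$, and \eqref{eq:g} is strictly parabolic in $g$ and contains only first derivatives of the other unknowns. Each remaining equation has scalar principal part in its own unknown, and contains at most two derivatives of $g$ and one of the others. Schauder estimates can therefore be iterated, improving $g$ first at each step.

We give weight one to $y_1,y_2,z,\eps$ and weight two to $\theta_1,\theta_2$. Thus $\kappa=9\eps^2+O(\eps^4)$ has weight two.

\begin{proposition}
\label{prop:cubic}
Up to terms of weight at least four, Equation \eqref{eq:centre} is:
\begin{equation}
\label{eq:cubic}
\begin{aligned}
\dot y_1&=y_1\big(6\theta_1+\tfrac{2}{21}\kappa+\tfrac47y_1^2-\tfrac87y_2^2-\tfrac9{14}z^2\big)\,,\\
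\dot y_2&=y_2\big(6\theta_2+\tfrac{2}{21}\kappa+\tfrac47y_2^2-\tfrac87y_1^2-\tfrac9{14}z^2\big)\,,\\
\dot z&=z\big(-\tfrac47\kappa+\tfrac{15}7(y_1^2+y_2^2)\big)\,.
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
\emph{Terms of weight two.} The map $R$ has no terms of weight less than two. We evaluate it on $\mathsf{u}_0$. The quadratic terms in \eqref{eq:p} cancel, and those in \eqref{eq:l} sum to $-24w^2$. The only other terms of weight two occur in \eqref{eq:g}. They equal $2T$, where:
\begin{gather}
\label{eq:T}
T=3(y_1^2+y_2^2)\,T_1+9z^2\,T_2+\tfrac\kappa2\,T_3\,,\\
T_1=\dd x_1\otimes\dd x_1\,,\qquad T_2=\tfrac12\big(\vert K\vert^2g_0-K^\flat\otimes K^\flat\big)\,,\qquad T_3=-\xi^\flat\otimes\xi^\flat\,.\nonumber
\end{gather}
The projection $P$ annihilates this weight-two part $R_2$, so the right-hand side of \eqref{eq:centre} starts in weight three. The invariance of the centre manifold reads:
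\begin{equation}
\label{eq:invariance}
L\Psi+(1-P)R=\partial_{\mathsf{u}_0}\Psi\cdot PR\,.
\end{equation}
Hence $\Psi$ starts with the weight-two term $\Psi_2=-L^{-1}R_2$, which has only the components $\gamma$, $p^i$ and $\ell^i$. For each $i$, the last two satisfy:
\begin{equation*}
(4-\Delta)p=2\ell\,,\qquad(\Delta+6)\ell+12p=-24w^2\,.
\end{equation*}
The function $w^2$ has components only in the eigenspaces $\Delta=0$ and $\Delta=10$. On these we find $p=\ell/2$ and $p=-\ell/3$, respectively, and in both cases the left-hand side of the second equation is $12\ell$. Therefore $\ell=-2w^2$. By Lemma \ref{lemma:response}, the metric component is $\gamma=\gamma_T+\cL_{Z_T}g_0$, and the weight-two part of $D$ is $-\nabla F_T$.

\emph{Effect of the metric.} On functions, $\Delta_g-\cL_D$ equals $\delta^g\dd-D\lrcorner\,\dd$. On two-forms these operators differ by exact forms, which are orthogonal to $B_0$. The summand $\cL_{Z_T}g_0$ changes $\delta\dd$ by the commutator $[\cL_{Z_T},\delta\dd]$, which sends each eigenform of $\delta\dd$ to a form orthogonal to it. What remains contributes $-\Lambda_0(T)y_i$ to $\dot y_i$ and $-\Lambda_2(T)z$ to $\dot z$, in the notation of Lemma \ref{lemma:shifts}. That lemma gives:
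\begin{equation}
\label{eq:shifts}
\Lambda_0(T)=\tfrac87(y_1^2+y_2^2)+\tfrac9{14}z^2-\tfrac2{21}\kappa\,,\qquad\Lambda_2(T)=-\tfrac{15}7(y_1^2+y_2^2)-\tfrac47\kappa\,.
\end{equation}

\emph{Remaining terms of weight three.} In \eqref{eq:p}, the other terms of $R$ of weight three are $-6(m_j-\frac13)p_j-4\ell p_j-\frac43p_j^3$, with $(p_1,p_2)=(w,-2w)$ and $\ell=-2w^2$. Their contribution to the equation for $w=(p_1-p_2)/3$ is:
\begin{equation*}
6\theta w+8w^3-4w^3\,.
\end{equation*}
Since $5\int x_1^4=\frac37$, this adds $6\theta_iy_i+\frac{12}7y_i^3$ to $\dot y_i$.

In \eqref{eq:B}, the only other term of weight three is $-\kappa z\,\xi^\flat\wedge(\dd x_3+\alpha_0)$. By \eqref{eq:alpha0} and \eqref{eq:moments}, it adds to $\dot z$ the quantity:
\begin{equation*}
-\tfrac53\kappa z\int\langle\dd x_3+\alpha_0,\alpha_0\rangle=-\tfrac53\kappa z\big(\tfrac25+\tfrac27\big)=-\tfrac87\kappa z\,.
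\end{equation*}
Together with \eqref{eq:shifts}, this gives \eqref{eq:cubic}.
\end{proof}

\begin{remark}
There is no term $z^3$ in \eqref{eq:cubic}, in agreement with Theorem \ref{thm:gradient}. The coefficients $-\frac9{14}$ and $\frac{15}7$ have opposite signs, which could not happen for the cubic part of a gradient system in orthogonal coordinates.
\end{remark}

\subsection{A predator-prey system}

For $\eps>0$ put $\kappa_0=\frac{16}{315}\kappa$. On the open octant $y_1,y_2,z>0$ we introduce:
\begin{equation}
\label{eq:rescale}
U_i=\frac{8y_i^2}{7\kappa_0}\,,\qquad U_3=\frac{9z^2}{7\kappa_0}\,,\qquad\mu_i=\frac{12\theta_i+\frac4{21}\kappa}{\kappa_0}\qquad(i=1,2)\,.
\end{equation}
In the time variable $\kappa_0s$, the system \eqref{eq:cubic} becomes:
\begin{equation}
\label{eq:LV}
\begin{gathered}
U_1'=U_1(\mu_1+U_1-2U_2-U_3)\,,\qquad U_2'=U_2(\mu_2+U_2-2U_1-U_3)\,,\\
U_3'=\tfrac{15}4\,U_3(U_1+U_2-6)\,.
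\end{gathered}
\end{equation}
This is a Lotka-Volterra system with two prey and one predator. Hopf bifurcations in such systems are classical \cite{TA}. Since only a countable set of parameters is geometric, we need a periodic orbit that survives perturbation, so we check that the bifurcation is non-degenerate.

\begin{lemma}
\label{lemma:Hopf}
Let $(\mu_1,\mu_2)=(v-3,v+9)$. There is a value of $v$ near $4$ for which $(5,1,v)$ is a non-degenerate equilibrium of \eqref{eq:LV}, and \eqref{eq:LV} has a hyperbolic periodic orbit in the open octant along which $U_3$ is not constant.
\end{lemma}

\begin{proof}
Products and exponentials of vectors are taken componentwise. In the coordinates $\zeta=(\log\frac{U_1}5,\log U_2,\log\frac{U_3}v)$, the system is:
\begin{equation*}
\zeta'=J_v(e^\zeta-1)\,,\qquad J_v=\begin{pmatrix}5&-2&-v\\-10&1&-v\\ \frac{75}4&\frac{15}4&0\end{pmatrix}.
\end{equation*}
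The characteristic polynomial of $J_v$ is $\lambda^3-6\lambda^2+(\frac{45}2v-15)\lambda-\frac{225}2v$. At $v=4$ it equals $(\lambda-6)(\lambda^2+75)$, and the real root has derivative $-\frac{15}{74}$ with respect to $v$. As the sum of the roots is constant, the complex pair crosses the imaginary axis transversally.

Let $J=J_4$, $\jj=\mathrm{i}\sqrt3$ and $\lambda=5\jj$. Right and left eigenvectors for $\lambda$ are:
\begin{equation*}
q=\big(3-5\jj,\ 15-5\jj,\ -\tfrac{15}2(3+\jj)\big)\,,\qquad q^*=(15-25\jj,\ 15-5\jj,\ 24+8\jj)\,.
\end{equation*}
The second and third derivatives of the vector field at $\zeta=0$ are $(a,b)\mapsto J(ab)$ and $(a,b,c)\mapsto J(abc)$. By \cite[Section 5.4]{Kuznetsov}, the first Lyapunov coefficient is a positive multiple of the real part of:
\begin{equation*}
c_1=\frac{q^*\cdot J\big(q^2\bar q-2q^2\bar q+\bar q\,(2\lambda-J)^{-1}Jq^2\big)}{2\,q^*\cdot q}=\lambda\,\frac{(q^*\bar q)\cdot(\lambda r-q^2)}{q^*\cdot q}\,,
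\end{equation*}
where the dot is the bilinear pairing and $r=(2\lambda-J)^{-1}q^2$. We compute:
\begin{gather*}
q^*\cdot q=-60(9+11\jj)\,,\qquad q^*\bar q=60\,(7,5,-12)\,,\\
q^2=\big(-66-30\jj,\ 150-150\jj,\ \tfrac{675}2(1+\jj)\big)\,,\qquad
r=\Big(\frac{468+703\jj}{105},\ \frac{-348+71\jj}{21},\ \frac{1332-335\jj}{28}\Big)\,.
\end{gather*}
It follows that:
\begin{equation*}
c_1=-\frac{5\jj\,(4563+13282\jj)}{7\,(9+11\jj)}\,,\qquad\mathrm{Re}\,c_1=\frac{346725}{1036}\neq0\,.
\end{equation*}
The third eigenvalue is $6\neq 0$. The Hopf bifurcation theorem therefore gives a small hyperbolic periodic orbit for every $v$ close to $4$ on one side. Since $q_3\neq0$, the function $U_3$ is not constant along it.
\end{proof}

\section{Breathers and non-gradient solitons}
\label{sec:main}

We now transfer the two solutions of Lemma \ref{lemma:Hopf} to $M$. Fix $v$ as in that lemma and let $\eps=n^{-1/2}$. By density, we can choose admissible $\theta_1,\theta_2$ for each large $n$ so that $(\mu_1,\mu_2)\to(v-3,v+9)$ as $n\to\infty$. Then $\theta_i=O(\eps^2)$. On compact subsets of the open $U$-octant, $y_1$, $y_2$ and $z$ are comparable to $\eps$. By Proposition \ref{prop:cubic} and Taylor's theorem, the vector field \eqref{eq:centre}, written in the variables \eqref{eq:rescale} and the time $\kappa_0s$, converges to \eqref{eq:LV} in $C^1$ on such subsets.

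Hyperbolic periodic orbits and non-degenerate equilibria persist under $C^1$-small perturbations. For every large $n$, the reduced system thus has a smooth periodic solution and a smooth stationary solution, whose $U$-coordinates converge to those in Lemma \ref{lemma:Hopf}.

\subsection{Shrinking breathers}

\begin{theorem}
\label{thm:breather}
In every sufficiently large dimension there is a closed simply connected manifold on which the generalized Ricci flow has a non-trivial shrinking breather, with positive Ricci curvature and exact torsion.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:reduction}, the periodic solution defines a periodic solution $(\bar g_s,\bar H_s)$ of \eqref{eq:normalized} on $M$, and hence a shrinking breather. Consider the quantity:
\begin{equation*}
I(\bar g,\bar H)=\mathrm{diam}(\bar g)^2\,\max_M\vert\bar H\vert^2_{\bar g}\,.
\end{equation*}
It is invariant under diffeomorphisms and scaling, so it is constant on self-similar solutions. Since $\mathsf{u}=O(\eps)$ in $H^6$, any two of the metrics $\bar g_s$ are bi-Lipschitz with constant $1+O(\eps)$. Moreover:
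\begin{equation*}
\vert\bar H\vert^2_{\bar g}=\vert H\vert_g^2+k\vert\alpha\vert_g^2=9z^2\vert K\vert^2+O(\eps^3)\,.
\end{equation*}
Hence $\max_sI/\min_sI$ converges, as $n\to\infty$, to the ratio $\max U_3/\min U_3$ along the orbit of Lemma \ref{lemma:Hopf}. This ratio is larger than one, so the breather is non-trivial for large $n$.

The component $\rho$ of $\Psi_2$ vanishes, so $\rho=O(\eps^3)$ and $\Phi=O(\eps)$ in $C^2$. The formulas in the proof of Proposition \ref{prop:reduction} then show that all Ricci eigenvalues of $\bar g_s$ are $3+O(\eps)$. This proves the theorem in all large even dimensions. For odd dimensions, take the product with a round $S^3$ of Einstein constant $3$ and zero torsion. The same argument applies to the product.
\end{proof}

\begin{corollary}
\label{cor:entropy}
On these manifolds, let $\mathcal{W}$ be a real function on the set of pairs $(g,H)$ with $\Ric^g>0$ and $H$ exact. Suppose that $\mathcal{W}$ is invariant under diffeomorphisms and scaling, and is non-decreasing along the generalized Ricci flow. Then $\mathcal{W}$ is constant along a solution that is not self-similar.
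\end{corollary}

\begin{proof}
The function $\mathcal{W}$ takes the same value at both ends of the breather.
\end{proof}

\noindent
For the Ricci flow, by contrast, Perelman's $\nu$-entropy has these invariance properties, is finite when $\Ric^g>0$, and increases strictly unless the solution is a soliton \cite{Perelman}.

\subsection{Non-gradient shrinking solitons}

The obstruction that we use is the case $\kappa=0$ of the divergence identity in \cite[Section 3.1]{MMS}.

\begin{lemma}
\label{lemma:divergence}
If $(g,H)$ is a shrinking soliton with $X=\nabla^g f$, then the one-form $\Theta(Y)=\langle\delta^gH+X\lrcorner H,Y\lrcorner H\rangle_g$ is exact.
\end{lemma}

\begin{proof}
Apply $\mathrm{div}_f=\mathrm{div}-X\lrcorner$ to the equation $\Ric^g+\nabla^g\dd f-3g=\frac12H\circ_gH$. By the contracted Bianchi identity, the left-hand side gives an exact form. Since $\dd H=0$, the right-hand side gives $\frac14\dd\vert H\vert_g^2-\frac12\Theta$.
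\end{proof}

\begin{theorem}
\label{thm:nongradient}
In every sufficiently large dimension there is a closed simply connected shrinking soliton of the generalized Ricci flow that is not gradient.
\end{theorem}

\begin{proof}
The stationary solution defines a shrinking soliton $(\bar g,\bar H)$ on $M$ with $X=\nabla^{\bar g}\Phi-D$. If its product with $S^3$ were gradient, restriction to a slice would show that it is gradient itself. It is therefore enough to treat $M$. Suppose that the soliton equations also hold with a vector field $\nabla^{\bar g}f$.

\emph{Step 1: $X=\nabla^{\bar g}f$.} Let $G$ be the group generated by $\mathrm{U}(n+1)$, the reflections in $x_2$ and $x_3$, the conjugation of $S^{2n+1}$ combined with the reflection in $x_5$, and, on each $N_{\theta_i}$, the group $\mathrm{SU}(3)\times\mathrm{SU}(2)\times\mathrm{U}(1)$ and complex conjugation. It preserves $\bar g$ and $X$. The field $X-\nabla^{\bar g}f$ is Killing, so $\Delta_{\bar g}f=-\mathrm{div}\,X$ and $\nabla^{\bar g}f$ is $G$-invariant. The isotropy groups of $G$ fix no non-zero vector orthogonal to the $S^4$-fibres. Hence $X-\nabla^{\bar g}f$ is tangent to the fibres, and it restricts to a $\Gamma$-invariant Killing field of $g$. No non-zero element of $\mathfrak{so}(5)$ commutes with $\Gamma$, so the Killing operator of $g_0$ is injective on $\Gamma$-invariant fields. Its symbol is injective, so the same holds for $g$ when $n$ is large. Thus $X=\nabla^{\bar g}f$.

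\emph{Step 2: expansion of $\Theta$.} By Lemma \ref{lemma:divergence}, the restriction of $\Theta$ to a fibre is closed. By \eqref{eq:codiff}, this restriction is:
\begin{equation*}
\langle\delta^gH-D\lrcorner H+k\,\xi^\flat\wedge\alpha\,,\ \cdot\,\lrcorner H\rangle_g+\big(\delta^g(k\alpha)-k\,\alpha(D)\big)\alpha\,.
\end{equation*}
We have $B=zB_0+B_3+O(\eps^4)$, where $B_3$ has weight three. Equation \eqref{eq:invariance} determines $B_3$ linearly from the terms of weight three in \eqref{eq:B}, which were listed in the proof of Proposition \ref{prop:cubic}. Consequently there are fixed one-forms $\Theta_0,\dots,\Theta_3$ such that, in $C^1$:
\begin{equation}
\label{eq:Theta}
\Theta=z^2\Theta_0+z^2\big(3(y_1^2+y_2^2)\,\Theta_1+z^2\,\Theta_2+\kappa\,\Theta_3\big)+O(\eps^5)\,.
\end{equation}
The tensors $B_0$, $x_3$, $\xi$, $T_2$ and $T_3$ are invariant under the orthogonal group of the $(x_1,x_2)$-plane, and hence so are $\Theta_2$ and $\Theta_3$.

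\emph{Step 3: computation of $\dd\Theta_1$.} Put $\varrho^2=x_3^2+x_4^2+x_5^2$. Away from $\varrho=0$, the metric $g_0$ is the warped product of a two-dimensional hemisphere $\Sigma$ with a two-sphere of radius $\varrho$, and $B_0=\varrho^3\nu_{S^2}$. The form $\Theta_0=9\,\dd(\varrho^2)$ is closed.

The form $\Theta_1$ is the first variation of $\Theta$ when $g$ and $D$ vary as dictated by the source $T_1$, and $H$ varies as an exact eigenform of $\dd\delta^g-\cL_D$. Within our symmetry class, this determines the variation of $H$ up to a multiple of $\dd B_0$. Such a multiple changes $\Theta_1$ by a multiple of $\Theta_0$, and the diffeomorphism term in Lemma \ref{lemma:response} changes it by a Lie derivative of $\Theta_0$. Neither affects $\dd\Theta_1$. We may therefore use the metric $e^{2tu}g_0$ and the vector field $-D=t\nabla F$, where:
\begin{equation*}
u=u_{T_1}=\tfrac14x_1^2-\tfrac1{12}\,,\qquad F=F_{T_1}=x_1^2-\tfrac15\,.
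\end{equation*}
We work modulo $t^2$. For a function $\beta$ on $\Sigma$, the equation $(\delta^g-D\lrcorner)\,\dd(\beta\nu_{S^2})=\lambda\beta\nu_{S^2}$ reads:
\begin{equation*}
L_0\beta+t\,\langle\dd(2u+F),\dd\beta\rangle=\lambda e^{2tu}\beta\,,\qquad L_0\beta:=\Delta_\Sigma\beta+2\langle\dd\log\varrho,\dd\beta\rangle\,.
\end{equation*}
We have $L_0\varrho^3=6\varrho^3$, $L_0(\varrho^3x_1^2)=\varrho^3(20x_1^2-2)$ and $\langle\dd(x_1^2),\dd(\varrho^3)\rangle=-6x_1^2\varrho^3$. Hence a solution is $\beta=\varrho^3(1+\frac67tx_1^2)$ with $\lambda=6-\frac57t$. For this solution:
\begin{equation*}
\Theta=\lambda\,(\varrho e^{tu})^{-4}\beta\,\dd\beta=\tfrac{3\lambda}2\Big(1+t\big(\tfrac17x_1^2+\tfrac13\big)\Big)\dd(\beta^{2/3})\,.
\end{equation*}
It follows that $\dd\Theta_1=\frac97\,\dd(x_1^2)\wedge\dd(\varrho^2)=-\frac97\,\dd(x_1^2)\wedge\dd(x_2^2)$.

This two-form is non-zero and changes sign when $x_1$ and $x_2$ are exchanged, whereas $\dd\Theta_2$ and $\dd\Theta_3$ are unchanged. Since $z^2(y_1^2+y_2^2)$ is comparable to $\eps^4$, Equation \eqref{eq:Theta} shows that $\dd\Theta\neq0$ for large $n$. This contradicts Step 2.
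\end{proof}

\appendix

\section{Quadratic tensors on the four-sphere}

We collect the computations on $(S^4,g_0)$ used in Proposition \ref{prop:cubic}. All averages follow from:
\begin{equation}
\label{eq:moments}
\int x_a^2=\tfrac15\,,\qquad\int x_a^4=\tfrac3{35}\,,\qquad\int x_a^2x_b^2=\tfrac1{35}\quad(a\neq b)\,.
\end{equation}
We call a symmetric tensor TT if it is trace-free and divergence-free. We have $\dd x_a\otimes\dd x_a=\frac12\nabla\dd(x_a^2)+x_a^2g_0$, so this tensor is $L^2$-orthogonal to all TT tensors.

The function $\phi=\vert K\vert^2-\frac25$ satisfies $\Delta\phi=10\phi$. Taking the trace and the divergence shows that the tensor $W_K$ defined by:
\begin{equation*}
K^\flat\otimes K^\flat=W_K+\big(\tfrac23\phi+\tfrac1{10}\big)g_0+\tfrac16\nabla\dd\phi
\end{equation*}
is TT. The TT part of the identity $\nabla^*\nabla(K^\flat\otimes K^\flat)=8K^\flat\otimes K^\flat-2(\dd x_1\otimes\dd x_1+\dd x_2\otimes\dd x_2)$ is $\nabla^*\nabla W_K=8W_K$. The same holds for $\xi$. Thus each of the tensors $T_1,T_2,T_3$ in \eqref{eq:T} has the form:
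\begin{equation*}
T=W+(a\phi+c)\,g_0+b\,\nabla\dd\phi\,,\qquad \Delta\phi=10\phi\,,\qquad\nabla^*\nabla W=8W\,,
\end{equation*}
with $W$ a TT tensor and the following data:
\begin{equation*}
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|ccc|ccc}
 &\phi&a&b&c&\int\phi\,x_1^2&\int\phi\,\vert K\vert^2&\int T(K,K)\\ \hline
T_1&x_1^2-\frac15&1&\frac12&\frac15&\frac8{175}&\frac6{175}&\frac15\\
T_2&\vert K\vert^2-\frac25&\frac16&-\frac1{12}&\frac3{20}&\frac6{175}&\frac{12}{175}&0\\
T_3&\vert\xi\vert^2-\frac25&-\frac23&-\frac16&-\frac1{10}&-\frac4{175}&-\frac8{175}&0
\end{array}
\end{equation*}
We define the following objects, and extend them linearly to combinations of the $T_i$:
\begin{equation*}
u_T=\tfrac a4\phi-\tfrac c6\,,\qquad\gamma_T=\tfrac15W+2u_T\,g_0\,,\qquad F_T=\big(b+\tfrac a2\big)\phi\,,\qquad Z_T=\tfrac b4\nabla\phi\,.
\end{equation*}
Primes denote linearizations at $g_0$.

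\begin{lemma}
\label{lemma:response}
The tensor $\gamma=\gamma_T+\cL_{Z_T}g_0$ satisfies $D'(\gamma)=-\nabla F_T$ and $L\gamma+2T=0$.
\end{lemma}

\begin{proof}
We have $\Ric'(W)=8W$ and $\Ric'(2ug_0)=(\Delta u)g_0-2\nabla\dd u$, while $\Ric'-3$ annihilates Lie derivatives of $g_0$. Hence $\Ric'(\gamma)-3\gamma+\nabla\dd F_T=T$. The formula $D'(\gamma)=\mathrm{div}\,\gamma-\frac12\nabla\mathrm{Tr}\,\gamma$ gives $D'(\gamma_T)=-2\nabla u_T$ and $D'(\cL_{Z_T}g_0)=-4Z_T$, whose sum is $-\nabla F_T$. Since $L\gamma=-2\Ric'(\gamma)+6\gamma+\cL_{D'(\gamma)}g_0$, the result follows.
\end{proof}

\begin{lemma}
\label{lemma:shifts}
Let $g_t=g_0+t\gamma_T$ and $\delta_t=\delta^{g_t}+t\,\nabla^{g_t}F_T\lrcorner$. Define:
\begin{equation*}
\Lambda_0(T)=5\,\frac{\dd}{\dd t}\Big\vert_{0}\int x_1\,\delta_t\dd x_1\,,\qquad\Lambda_2(T)=\frac53\,\frac{\dd}{\dd t}\Big\vert_{0}\int\langle B_0,\delta_t\dd B_0\rangle\,.
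\end{equation*}
On $(T_1,T_2,T_3)$, the values of $\Lambda_0$ are $(\frac8{21},\frac1{14},-\frac4{21})$ and the values of $\Lambda_2$ are $(-\frac57,0,-\frac87)$.
\end{lemma}

\begin{proof}
Write $u=u_T$ and $F=F_T$, and note that $\int F=0$. The operator $\delta_t$ is the adjoint of $\dd$ for the metric $g_t$ and the measure $e^{-tF}\nu_{g_t}$. Hence $\frac15\Lambda_0$ and $\frac35\Lambda_2$ are the first variations of the integrals of $\vert\dd x_1\vert_{g_t}^2-4x_1^2$ and $\vert\dd B_0\vert^2_{g_t}-6\vert B_0\vert_{g_t}^2$ against this measure, divided by the volume of $g_0$.

In the first case $W$ does not contribute. Using $\vert\dd x_1\vert^2=1-x_1^2$, we obtain:
\begin{equation*}
\Lambda_0(T)=5\int\big((2u-F)(1-x_1^2)-4(4u-F)x_1^2\big)=\tfrac43c+5(5b-2a)\int\phi\,x_1^2\,.
\end{equation*}
In the second case we use $\vert\dd B_0\vert^2=9\vert K\vert^2$ and $\vert B_0\vert^2=1-\vert K\vert^2$, together with:
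\begin{gather*}
\dd B_0\circ\dd B_0=9\big(\vert K\vert^2g_0-K^\flat\otimes K^\flat\big)\,,\\
B_0\circ B_0=\vert B_0\vert^2g_0-\dd x_1\otimes\dd x_1-\dd x_2\otimes\dd x_2+K^\flat\otimes K^\flat\,.
\end{gather*}
These identities give:
\begin{equation*}
\tfrac35\Lambda_2(T)=3\int W(K,K)-\int(18u+15F)\vert K\vert^2\,.
\end{equation*}
Since $\nabla_KK=-\frac12\nabla\vert K\vert^2$, we have $\int(\nabla\dd\phi)(K,K)=5\int\phi\vert K\vert^2$. Expressing $W$ in terms of $T$, we arrive at:
\begin{equation*}
\Lambda_2(T)=5\int T(K,K)-25(a+2b)\int\phi\,\vert K\vert^2\,.
\end{equation*}
The stated values now follow from the table.
\end{proof}

\end{document}
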